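\documentclass[12pt, notitlepage]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\Nm}{\mathrm N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{The Keating--Snaith central limit theorem for $\log|L(\tfrac12,\pi)|$ in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent Keating and Snaith \cite{KeSn} conjectured that Selberg's central limit theorem has an analogue for the central values in a family of $L$-functions. In this paper we prove their conjecture unconditionally for a family of cusp forms over $\Q$ whose degree tends slowly to infinity. In particular, almost all central values in this family are non-zero.

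Let $n\ge 4$, let $q$ be a large prime, and fix a cuspidal representation $\sigma$ of $GL_n(\mathbb F_2)$. The family consists of the cuspidal automorphic representations $\pi$ of $GL_n(\A)$ with central character of finite order, which are supercuspidal of type $\sigma$ at $2$, have conductor dividing $q$ at $q$, and are unramified at all other primes. We count $\pi$ with the harmonic weight $h(\pi)/L^{(2q)}(1,\pi,\mathrm{Ad})$ of the Kuznetsov formula, where $h$ is a product of local weights that cuts off the archimedean conductor smoothly at $q$. Section 2 gives the exact definition. We write $\Pb$ and $\E$ for the resulting probability and expectation.

\begin{theorem}\label{main}
There is a function $q_0(n)$ such that, if $n\to\infty$ and $q\ge q_0(n)$, then for every fixed real number $V$
$$
\Pb\Big(\log|L(\tfrac12,\pi)|\ge V\sqrt{\tfrac12\log\log q}\Big)\longrightarrow\frac1{\sqrt{2\pi}}\int_V^\infty e^{-u^2/2}\,du .
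$$
Consequently $\Pb(L(\tfrac12,\pi)\neq0)\to1$.
\end{theorem}

Equivalently, for each fixed degree $n\ge n_0(\epsilon)$ and all large $q$, the two sides differ by at most $\epsilon$, and a harmonic proportion at least $1-\epsilon$ of the central values is non-zero. There is no average over $t$, since the family contains at most one of the twists $\pi\otimes|\det|^{it}$. We do not obtain an exact limit law for a fixed $n$.

We now describe the argument. Many of our error terms tend to zero as $q\to\infty$ when $n$ and some auxiliary parameters are fixed. These parameters may be drawn from a countable set, so by a diagonal argument we can choose $q_0(n)$ to make all such errors $o(1)$. Write $L(s)=L(s,\pi)=\sum\lambda(m)m^{-s}$ and $\log L(s)=\sum b(m)m^{-s}$, and for $0<\theta<2$ put
$$
\cP_\theta(s)=\sum_{m\le q^\theta}\frac{b(m)}{m^s},\qquad R_\theta(t)=\cP_1(\tfrac12+it)-\cP_\theta(\tfrac12+it).
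$$

\begin{proposition}\label{P1}
{\rm(a)} The law of $\re\cP_1(\tfrac12)/\sqrt{\tfrac12\log\log q}$ tends to the standard Gaussian.

{\rm(b)} Given $\epsilon>0$ there is an integer $I$ with the following property. For every $A$ there are $\eta_1,\dots,\eta_I\in(0,\tfrac14]$ such that $\max_i\re R_{4\eta_i}(0)\ge A$ with probability at least $1-\epsilon+o(1)$.
\end{proposition}

It is therefore enough to show that $\log|\xi(0)|$ is bounded in probability, where
$$
\xi(t)=L(\tfrac12+it)\exp(-\cP_1(\tfrac12+it)).
$$
The analytic conductor is usually at most $q^{2+o(1)}$. For $0<\eta\le\frac14$ let $L_\eta(s)$ be the Dirichlet series for $L(s)$ truncated smoothly at $q^{2-\eta}$ (see Section 5), and define $\xi_\eta(t)$ like $\xi(t)$ with $L_\eta$ in place of $L$. The truncation is accurate whenever $\re R_{4\eta}$ is large, and by Proposition \ref{P1}(b) this nearly always happens for some $\eta$.

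\begin{proposition}\label{P2}
Given $\epsilon>0$ there is $B$ such that, for every fixed $\eta\in(0,\frac14]$ and any $|t|\le1/\log q$, we have $|\xi(t)-\xi_\eta(t)|\le B\exp(-\re R_{4\eta}(t))$ with probability at least $1-\epsilon+o(1)$.
\end{proposition}

The real difficulty is that many $\pi$ might have a zero at or extremely close to $\frac12$. Subharmonicity rules this out at some nearby point.

\begin{proposition}\label{P3}
Given $\epsilon>0$ there is $\delta>0$ such that $\Pb(|\xi(t)|\le\delta)\le\epsilon+o(1)$ for some $t=t(n,q)$ with $|t|\le1/\log q$.
\end{proposition}

To return to $t=0$ we show that the central point is statistically indistinguishable from its neighbours. This requires high moments of long sums over primes, with no loss of a power of $q$ or of $\log q$. The next result is the heart of the paper.

\begin{proposition}\label{P4}
There is an absolute constant $C$ with the following property. Fix $0<\eta<1$, an integer $k\ge1$, and $n\ge Ck^2\eta^{-3}$. If $q$ is large, and the numbers $a_p$ are supported on the primes $p\ne q$ with $q^\eta<p\le q^{2-\eta}$ and satisfy $\sum|a_p|^2\le1$, then
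$$
\E\Big|\sum_p a_p\lambda(p)\Big|^{2k}\le(Ck\eta^{-3/2})^{2k}.
$$
\end{proposition}

We do not evaluate these moments. They grow slowly enough to determine the limit laws, and we show that they hardly change under a small vertical shift.

\begin{proposition}\label{P5}
Fix $\eta_1,\dots,\eta_I\in(0,\frac14]$ and put $\mathbf X(t)=(\xi_{\eta_i}(t),R_{4\eta_i}(t))_{i\le I}$. If $|t|\le1/\log q$ then the laws of $\mathbf X(t)$ are tight, and $\E F(\mathbf X(t))-\E F(\mathbf X(0))\to0$ for every bounded continuous $F$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\epsilon>0$. By Proposition \ref{P3} choose $\delta$ and $t$ with $\Pb(|\xi(t)|\le4\delta)\le\epsilon+o(1)$. Take $I$ from Proposition \ref{P1}(b), and $B$ from Proposition \ref{P2} applied with $\epsilon/I$. Choose $A$ with $Be^{1-A}\le\delta$, and then choose the $\eta_i$.

Outside a set of probability $2\epsilon+o(1)$, the inequality $|\xi(0)|\le\delta$ implies that $|\xi_{\eta_i}(0)|\le2\delta$ and $\re R_{4\eta_i}(0)\ge A$ for some $i$. By Proposition \ref{P5}, the probability of this last event exceeds by at most $o(1)$ the probability that $|\xi_{\eta_i}(t)|<3\delta$ and $\re R_{4\eta_i}(t)>A-1$ for some $i$. Outside a set of probability $\epsilon+o(1)$, that in turn implies $|\xi(t)|\le4\delta$. Hence $\Pb(|\xi(0)|\le\delta)\le4\epsilon+o(1)$.

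On the other side, $\xi(0)$ is bounded in probability by Propositions \ref{P2} and \ref{P5} with $\eta=\frac14$. Thus $\log|L(\frac12)|-\re\cP_1(\frac12)$ is bounded in probability, and Proposition \ref{P1}(a) finishes the proof.
\end{proof}

Sections 2 and 3 set up the family and its geometry, and Sections 4 to 8 prove the propositions. Earlier work is discussed in Section 9.

\section{The family}

\noindent In Sections 2, 3 and 7 implied constants may depend on $n$, unless we say otherwise. A quantity is \emph{negligible} if it is $O(q^{-A})$ for every $A$, when $n$ and the other parameters are fixed.

Let $G=GL_n$ act on row vectors, and put $e=(0,\dots,0,1)$. Let $N$ be the upper unipotent subgroup, $\psi$ the standard character of $N(\Q)\backslash N(\A)$, and $Z=\R_{>0}$ the positive scalars. Put $[G]=ZG(\Q)\backslash G(\A)$, $K_p=G(\Z_p)$, and $K_1(q)=\{k\in K_q:ek\equiv e \bmod q\}$. Let $\mathcal H$ consist of the functions in $L^2([G])$ that are right invariant under $K_1(q)$ and all $K_p$ with $p\nmid2q$, and are $\sigma$-isotypic under $K_2$. The last condition makes every constant term vanish, so $\mathcal H$ is spanned by cusp forms from our family.

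Put $D=\diag(q,\dots,q,1)$. For a real matrix $Y$ let $\|Y\|_*$ be the operator norm of $qD^{-1}Y$, which is $Y$ with its last row multiplied by $q$. Then
\begin{equation}\label{star}
\|Y\|_*=q\sup_{x\neq 0}\frac{|xY|}{|xD|},\qquad \|YY'\|_*\le\|Y\|_*\|Y'\|_*,\qquad |xYD|\le\|Y\|_*|xD|.
\end{equation}
Regarding matrices as right derivatives, put $\cS_l(\phi)=\sup\|Y_1\cdots Y_l\phi\|$, the supremum being over $\|Y_i\|_*\le1$.

We define a left $(N(\A),\psi)$-equivariant function $W=\prod_vW_v$ as follows.
\begin{itemize}
\item For $p\nmid2q$, $W_p(uk)=\psi(u)$ on $N(\Q_p)K_p$.
\item $W_q(uk)=\psi(u)$ on $N(\Q_q)K_1(q)$.
\item $W_2(uak)=\psi(u)B_\sigma(k)$ on $N(\Q_2)aK_2$, where $a=\diag(2^{1-n},\dots,2^{-1},1)$ and $B_\sigma$ is the Bessel function of $\sigma$.
\item $W_\infty(uzb)=\psi(u)\Phi(qD^{-1}(b-1))$ for $u\in N(\R)$, $z\in Z$, and $b$ lower triangular with $b_{nn}=1$. Here $\Phi\neq0$ is a fixed smooth function on the lower triangular matrices with last entry $0$, supported on those of norm at most $\frac12$.
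\end{itemize}
Each $W_v$ vanishes off the indicated set. We scale $W$ to have norm $1$ on $ZN(\A)\backslash G(\A)$. When $\|h-1\|_*\le\frac34$, the quantities $u$, $z$ and $qD^{-1}(b-1)$ in the factorization $h=uzb$ are smooth functions of $qD^{-1}(h-1)$, uniformly in $q$. With \eqref{star} this gives $\cS_l(W)\ll_l1$.

Form the Poincar\'e series $\phi_0(g)=\sum_{\gamma\in N(\Q)\backslash G(\Q)}W(\gamma g)\in\mathcal H$. The support of $W$ lies in $ZN(\Q)$ times a compact set independent of $q$. So the sum has $O(1)$ non-zero terms, and
\begin{equation}\label{smooth}
\cS_l(\phi_0)\ll_l1 .
\end{equation}
We shall see that $\|\phi_0\|\sim1$. If $\phi_0^\pi$ is the projection of $\phi_0$ to $\pi$, we define
$$
\Pb(\{\pi\})=\|\phi_0^\pi\|^2/\|\phi_0\|^2 .
$$
Unfolding, and the Rankin--Selberg formula for the Petersson norm, show that this is proportional to $h(\pi)/L^{(2q)}(1,\pi,\mathrm{Ad})$. Here $h=h_2h_qh_\infty$, and $h_v$ is the sum of $|\langle W_v,W'\rangle|^2$ over an orthonormal basis of the Whittaker model of $\pi_v$. This is the type of weight used in \cite{JN,Jana}. Only the definition will be needed.

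Let $\mu=(\mu_p)_{p\nmid2q}$ be a collection of partitions with at most $n$ parts, almost all empty, and put $\Nm\mu=\prod p^{|\mu_p|}$. Let $\chi_\mu(\pi)$ be the product of the corresponding Schur polynomials in the Satake parameters. Let $T_\mu$ be the Hecke operator that acts on $\pi$ by $\overline{\chi_\mu(\pi)}$; its norm is at most $(\Nm\mu)^{O(1)}$. We use the Shintani--Casselman--Shalika formula in the following form \cite{FGKV}: the functions $W_\mu=T_\mu W$ are orthonormal, and $W_\mu$ is obtained from $W$ by replacing each $W_p$ by a function supported on $N(\Q_p)p^{\mu_p}K_p$. With $\phi_\mu=T_\mu\phi_0$ we have
\begin{equation}\label{gram}
\E\,\overline{\chi_\mu}\chi_\nu=\langle\phi_\mu,\phi_\nu\rangle/\|\phi_0\|^2 .
\end{equation}

The Euler factor of $L(s)$ at $2$ is trivial. At every prime the local parameters are at most $p^{\frac12-\frac1{n^2+1}}$ in size \cite{LRS,MS}.

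\section{Cusp forms and lattices}

\noindent To $g\in G(\A)$ attach the lattices
$$
\Lambda_g=\{x\in\Q^n:xg_p\in\Z_p^n\text{ for all }p\},\qquad \Lambda'_g=\{x\in\Lambda_g:xg_q\in\Z_qe+q\Z_q^n\},
$$
equipped respectively with the norms
$$
|x|_g=|xg_\infty|\,|\det g|_\A^{-1/n},\qquad |x|'_g=|xg_\infty D|\,|\det g|_\A^{-1/n}.
$$
Then $\Lambda_g$ has covolume $1$. Let $m_1\le\dots\le m_n$ be the successive minima of $\Lambda'_g$. For a rational subspace $S$, let $H(S)$ and $H'(S)$ be the covolumes of $\Lambda_g\cap S$ and $\Lambda'_g\cap S$. Let $\ell(S)$ be the last successive minimum of $\Lambda_g\cap S$, and $\rho(S)$ the first minimum of the quotient $\Lambda_g'/(\Lambda_g'\cap S)$. Put $d(S)=q^{2\dim S}H(S)/H'(S)$. Computing the index and the Gram determinant gives
\begin{equation}\label{dS}
d(S)=[\Lambda'_g\cap S:q\Lambda_g\cap S]\,\big(1-(1-q^{-2})|e_S|^2\big)^{-1/2},
\end{equation}
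where $e_S$ is the orthogonal projection of $e$ to the real span of $Sg_\infty$. Thus $d(S)$ increases with $S$, and $1\le d(S)\le q^2$.

Put $\omega=n^{-4}$. For a proper non-zero subspace $S$, and for $v\in\Q^n$, define
$$
\cN_S=\{g:\rho(S)>q^{2+\omega}\ell(S)\},\qquad\cN(v)=\bigcup_{S\ni v}\cN_S,\qquad\cN=\cN(0).
$$
Smooth cusp forms have almost no mass on $\cN$. We need this more generally for functions $F(g,v)$ on $G(\A)\times\Q^n$ which satisfy $F(z\gamma g,v\gamma^{-1})=F(g,v)$ for $z\in Z$, $\gamma\in G(\Q)$, and which transform on the right like elements of $\mathcal H$. Put $\|F\|^2=\int_{[G]}\sum_v|F(g,v)|^2dg$. The elements of $\mathcal H$ are the functions supported on $v=0$.

\begin{lemma}\label{decay}
For every $l$ we have $\|1_{g\in\cN(v)}F\|\ll_lq^{-l\omega}\cS_l(F)$.
\end{lemma}

\begin{proof}
Since $q\Lambda_g\subset\Lambda_g'$ and $|x|'_g\le q|x|_g$, the condition $g\in\cN_S$ makes every vector of $\Lambda_g$ outside $S$ longer than $\ell(S)$. So $g$ lies in at most one $\cN_S$ of each dimension.

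Let $v\in S$, and let $U_S$ be the abelian group of matrices $1+X$ with $X\in\mathrm{Hom}(\Q^n/S,S)$. It fixes $v$, and $U_S(\A)$ preserves $\cN_S$. For $g\in\cN_S$, the right invariance of $F$ shows that $u\mapsto F(ug,v)$ on $U_S(\Q)\backslash U_S(\A)$ descends to the real torus with period lattice
$$
\mathrm{Hom}\big(\Lambda'_g/(\Lambda'_g\cap S),\ 2q(\Lambda_g\cap S)\big).
$$
Its mean is zero, because $\sigma$ is cuspidal. Give this lattice the norm $\|g_\infty^{-1}Xg_\infty\|_*$, which by \eqref{star} is $q\sup|xX|_g/|x|'_g$. By the transference theorem, all successive minima of the dual of $\Lambda'_g/(\Lambda'_g\cap S)$ are $\ll1/\rho(S)$. So the period lattice contains a full set of independent rank one maps of norm $\ll q^2\ell(S)/\rho(S)\le q^{-\omega}$, and every non-zero frequency has size $\gg q^\omega$.

By Parseval, the mean square of $F$ on the torus is $\ll q^{-2l\omega}$ times the sum of the mean squares of the $Y_1\cdots Y_lF$. Here the $Y_i$ run over the matrices $E_{ab}$ with $a<n$ and $q^{-1}E_{nb}$. Integrate over the orbits of $U_S(\A)$ and sum over $v$ and $S$, using the first paragraph.
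\end{proof}

Call $v\in\Lambda_g$ \emph{marked} if $vg_q\equiv e\bmod q$ and $|v|'_g\le2|v|_g$.

\begin{lemma}\label{geom}
Let $q$ be large.

{\rm(a)} If $g\notin\cN$, then $q^{2(j-1)}\le q^{1/n}m_j^jm_1^{n-j}$ for $1\le j\le n$. In particular $m_1^n\ge q^{-1/n}$.

{\rm(b)} If $g\notin\cN$, and $v\ne v'$ are marked with $|v|_g\le|v'|_g\le q^{1/2}$, then $v$ and $v'$ are linearly independent and $|v'|_g\le2|v|_g$.

{\rm(c)} If $0\neq v\in\Lambda'_g$ and $(|v|'_g)^n\le q^{2-1/n}$, then $g\notin\cN(v)$ implies $g\notin\cN$.
\end{lemma}

\begin{proof}
Suppose that $g\notin\cN(v)$, and let $S\ne0$ contain $v$. If $S$ is proper, a shortest vector of the quotient lattice gives $S_1\supset S$, of one more dimension, with $H'(S_1)/H'(S)=\rho(S)\le q^{2+\omega}\ell(S)$. Hence $H(S_1)/H(S)\le q^\omega\ell(S)d(S_1)/d(S)$. Since $\ell(S_1)\ll\ell(S)+H(S_1)/H(S)$, we obtain $\ell(S_1)/d(S_1)\ll q^\omega\ell(S)/d(S)$. Iterating,
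\begin{equation}\label{chain}
1\ll\ell(\Q^n)\ll q^{2+n\omega}\ell(S)/d(S).
\end{equation}
When $S$ is a line, the right side is $q^{n\omega}H'(S)$.

For (a), this gives $\ell(\Q^n)\ll q^{n\omega}m_1$. If $S$ is spanned by vectors attaining $m_1,\dots,m_j$, then
$$
1\le H(S)\ell(\Q^n)^{n-j}\ll q^{2-2j}m_j^j\cdot q^{n^2\omega}m_1^{n-j}.
$$

For (b), let $S$ be the span of $v$ and $v'$. By \eqref{dS} we have $d(S)\ge d(\Q v)\ge q^2/2$, so that $\ell(S)\gg q^{-n\omega}$ by \eqref{chain}. The vector $w=(v'-v)/q$ lies in $\Lambda_g$, and $0<|w|_g\le2q^{-1/2}$. Therefore $S$ is not a line. If $|v'|_g>2|v|_g$, then both $vg_\infty$ and $wg_\infty$ make an angle $O(1/q)$ with the line $\R e$. Subtracting a multiple of $w$ from $v$ gives a second independent vector of length $O(q^{-1/2})$, which is again impossible.

For (c), we have $\ell(\Q^n)\ll q^{n\omega}|v|'_g$. If $g\in\cN_S$ with $v\notin S$, then $\ell(S)<q^{-2}\rho(S)\le q^{-2}|v|'_g$. This gives the contradiction $1\le\ell(S)\ell(\Q^n)^{n-1}\ll q^{1/n^2-1/n}$.
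\end{proof}

\begin{lemma}\label{orth}
{\rm(a)} Fix $\theta<2-1/n$. If $\Nm\mu,\Nm\nu\le q^\theta$, then $\E\,\overline{\chi_\mu}\chi_\nu-\delta_{\mu=\nu}$ is negligible. So is $\|\phi_0\|-1$.

{\rm(b)} There is a constant $B_n$ such that $\E\,\overline{\chi_\mu}\chi_\nu$ is negligible whenever $B_n\Nm\mu\le\Nm\nu\le q^{n/3}$.
\end{lemma}

\begin{proof}
Let $F_\mu(g,v)$ be the sum of $W_\mu(\gamma g)$ over the $\gamma\in N(\Q)\backslash G(\Q)$ with $e\gamma=v$, so that $\phi_\mu(g)=\sum_vF_\mu(g,v)$. The last row and the determinant of $\gamma g$ show that $F_\mu(g,v)=0$ unless $v$ is marked and $|v|_g^n\asymp\Nm\mu$. The usual Fourier expansion on the mirabolic subgroup gives $\langle F_\mu,F_\nu\rangle=\langle W_\mu,W_\nu\rangle=\delta_{\mu=\nu}$, and likewise $\cS_l(F_\mu)\ll_l1$. By \eqref{smooth} and Lemma \ref{decay}, $\phi_\mu$ has negligible mass on $\cN$.

In case (a), parts (a) (with $j=2$) and (b) of Lemma \ref{geom} show that for $g\notin\cN$ at most one $v$ contributes to $\phi_\mu(g)$ and $\phi_\nu(g)$ together. So $\phi_\mu\overline{\phi_\nu}=\sum_vF_\mu\overline{F_\nu}$ there. By Lemma \ref{geom}(c) and Lemma \ref{decay}, $F_\mu$ also has negligible mass on $g\in\cN$. Hence $\langle\phi_\mu,\phi_\nu\rangle-\delta_{\mu=\nu}$ is negligible. In case (b), Lemma \ref{geom}(b) shows that $\phi_\mu\overline{\phi_\nu}$ vanishes outside $\cN$. Now use \eqref{gram}.
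\end{proof}

\section{Proof of Proposition \ref{P1}}

\noindent By Lemma \ref{orth}(a), the Satake parameters at $p\nmid2q$ have the moments of independent Haar distributed matrices $U_p\in U(n)$, up to negligible errors, for polynomials of length at most $q^\theta$ with $\theta<2$ fixed. Recall that $\mathrm{tr}\,U_p$ is rotation invariant, that $\E|\mathrm{tr}\,U_p^k|^2=\min(k,n)$, and that $\E|\mathrm{tr}\,U_p|^{2k}\le k!$. Since $b(2^k)=0$ and $b(q)=o(\sqrt q)$, we obtain for any coefficients $c_m$
\begin{equation}\label{ms}
\E\Big|\sum_{m\le q^\theta}\frac{c_mb(m)}{\sqrt m}\Big|^2\le2\sum_{p^k\le q^\theta}\frac{|c_{p^k}|^2}{p^k}+o(\max|c_m|^2).
\end{equation}

Fix $k$. The first $k$ moments of $\re\sum_{2<p\le q^{1/k}}\lambda(p)p^{-1/2}$, divided by $\sqrt{\frac12\log\log q}$, tend to those of the standard Gaussian. By \eqref{ms} the other terms of $\cP_1(\frac12)$ have bounded mean square. So every limit law in (a) has Gaussian moments of all orders below $k$. As $k$ is arbitrary, (a) follows.

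For (b), let $\theta$ be small and put $\eta_i=\theta^i/4$ and $Y_i=\re R_{\theta^i}(0)/\sqrt{\frac12\log(1/\theta)}$. By \eqref{ms}, $\E Y_1^2$ is bounded by an absolute constant, so we may choose $M=M(\epsilon)$ with $\Pb(Y_1<-M)\le\epsilon/3$. Choose $I$ so that a standard Gaussian random walk exceeds $M+2$ within $I-1$ steps with probability at least $1-\epsilon/3$.

Up to $o(1)$ in mean square, $Y_{i+1}-Y_i$ is a sum over the primes in $(q^{\theta^{i+1}},q^{\theta^i}]$. The joint moments of these sums, of order up to $1/\theta$, tend to those of independent standard Gaussians. By the method of moments, if $\theta$ is small enough then $\max_iY_i\ge1$ with probability at least $1-\epsilon+o(1)$. It remains to require also that $\frac12\log(1/\theta)\ge A^2$.

\section{Proof of Proposition \ref{P2}}

\noindent We first control the variation of the prime sums. Put
$$
\Delta_{\theta,t}(z)=\cP_\theta\Big(\frac12+it+\frac z{\theta\log q}\Big)-\cP_\theta\Big(\frac12+it\Big).
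$$
For $\re z\ge-A$ and $m\le q^\theta$, we have $|m^{-z/(\theta\log q)}-1|\ll_A(|z|\log m/(\theta\log q))^{1/16}$ and also $\ll_A1$. So \eqref{ms} gives, for each fixed $\theta$ and with a constant depending only on $A$,
\begin{equation}\label{inc}
\E|\Delta_{\theta,t}(z)|^2\ll_A(1+|z|)^{1/8}.
\end{equation}

\begin{lemma}\label{tight}
Given $A$ and $\epsilon$ there is $B$, independent of $\theta$ and $t$, such that with probability at least $1-\epsilon+o(1)$ we have $|\Delta_{\theta,t}(z)|\le B(1+|z|)^{5/8}$ throughout the strip $|\re z|\le A$.
\end{lemma}

\begin{proof}
By \eqref{inc}, the integral of $|\Delta_{\theta,t}(z)|^2(1+|z|)^{-5/4}$ over the strip $|\re z|\le A+1$ has expectation $O_A(1)$. Apply Markov's inequality, and the mean value inequality on unit discs.
\end{proof}

Fix a smooth function $\Psi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and of Gevrey order less than $4/3$. Then $\hat\Psi(z)=-\int\Psi'(u)e^{uz}du$ satisfies $\hat\Psi(x+iy)\ll e^{\max(x,0)}e^{-|y|^{3/4}}$. Define
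$$
L_\eta(s)=\sum_m\frac{\lambda(m)}{m^s}\Psi\Big(\frac{\log m}{\eta\log q}-\frac2\eta+2\Big),\qquad k_\eta(z)=e^{(2/\eta-2)z}\frac{\hat\Psi(z)}z .
$$
Only $m\le q^{2-\eta}$ occur. In this range $L(s)$ has the same coefficients as the everywhere absolutely convergent series $\exp\cP_{2-\eta}(s)$. Hence
\begin{equation}\label{mellin}
L_\eta(s)=\frac1{2\pi i}\int_{(1)}\exp\cP_{2-\eta}\Big(s+\frac z{\eta\log q}\Big)k_\eta(z)\,dz .
\end{equation}

Let $C(\pi)$ be the analytic conductor: the product of the arithmetic conductor, which divides $2^nq$, and $\prod(1+|\kappa_j|)$, where $\prod\Gamma_\R(s+\kappa_j)$ is the gamma factor.

\begin{lemma}\label{cond}
We have $C(\pi)\le q^2\log q$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
The Capelli determinant $\det(E_{ab}+(u+\frac{n+1}2-a)\delta_{a=b})$ is central in the enveloping algebra, and acts on $\pi_\infty$ by $\prod(u+\beta_j)$, where $\beta$ is the infinitesimal character \cite{HU}. Each of its monomials has at most one factor from the last row. So \eqref{smooth} gives $\E\prod|u+\beta_j|^2\ll_nq^2$ for $u=0,\dots,n$. These values control the coefficients of the polynomial, and hence its Mahler measure. Thus $\E\prod(1+|\beta_j|)^2\ll_nq^2$. Since $\prod(1+|\kappa_j|)\asymp_n\prod(1+|\beta_j|)$, the lemma follows.
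\end{proof}

\begin{lemma}\label{afe}
Fix $n$ and $\eta$, let $q$ be large, and suppose that $C(\pi)\le q^2\log q$. Let $s=\frac12+\frac x{\log q}+it$ with $0\le x\le\sqrt{\log q}$ and $|t|\le1/\sqrt{\log q}$. Then, with an absolute implied constant,
$$
L(s)-L_\eta(s)\ll e^{-x}\int_\R\Big|\exp\cP_{4\eta}\Big(\frac12+it+\frac{1+iy}{\eta\log q}\Big)\Big|e^{-|y|^{3/4}/2}dy+\frac1q .
$$
\end{lemma}

\begin{proof}
Write the functional equation as $L(s)=\gamma(s)\overline{L(1-\bar s)}$. The factor $\gamma$ is holomorphic for $\re s\le\frac12$, and has modulus $1$ on the critical line. Fix an even integer $B\ge4+2/\eta$. The recurrence for the gamma function bounds $\gamma(\frac12-u)$ on $\re u=B$, and the three lines theorem applied to $\gamma(\frac12-u)(1+u)^{-nB}$ then gives
\begin{equation}\label{gamma}
|\gamma(\tfrac12-u)|\le(c_{n,B}C(\pi))^{\re u}|1+u|^{nB}\qquad(0\le\re u\le B).
\end{equation}

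Put $s'=s+z/(\eta\log q)$. Then $L_\eta(s)$ is the integral of $L(s')k_\eta(z)/(2\pi i)$ over a line far to the right. Move this line to $\re s'=\frac12-B$, collecting the residue $L(s)$, and apply the functional equation. On the new line
$$
L(1-\bar s')=\exp\cP_{4\eta}(1-\bar s')+O_n(q^{-4\eta(B-1)}).
$$
By \eqref{gamma}, the error term contributes $\ll_{n,B}q^{(2+\eta)B-(2-2\eta)B-4\eta(B-1)}\le q^{-2}$.

In the remaining integral move back to $\re s'=\frac12-1/(\eta\log q)$, where $z=-1-\eta x+iy$. No pole is crossed. Here $k_\eta(z)\ll e^{-2/\eta-x}e^{-|y|^{3/4}}$, while \eqref{gamma} gives $\gamma(s')\ll e^{2/\eta+|y|^{1/2}}$ for large $q$. Both constants are absolute, and the lemma follows.
\end{proof}

To prove Proposition \ref{P2}, take $x=0$ and divide by $\exp\cP_1(\frac12+it)$. We obtain
$$
\xi(t)-\xi_\eta(t)\ll e^{-\re R_{4\eta}(t)}\int_\R\exp\big(|\Delta_{4\eta,t}(4+4iy)|-\tfrac12|y|^{3/4}\big)dy+q^{-1}|e^{-\cP_1(\frac12+it)}| .
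$$
Since $\frac58<\frac34$, Lemma \ref{tight} bounds the integral in terms of $\epsilon$ alone, with probability at least $1-\epsilon+o(1)$. By \eqref{ms}, the last term is $o(1)$ in probability and $R_{4\eta}(t)$ is bounded in probability. So the last term may be absorbed in the first.

\section{Proof of Proposition \ref{P3}}

\noindent Consider the entire function $\Xi(z)=L(\frac12+\frac z{\log q})\exp(-\cP_1(\frac12))$ on the half-disc
$$
\mathcal D=\{z=x+iv:\ x\ge0,\ |z|\le2x_0\},
$$
where $x_0$ is a large constant. Take $\eta=\frac14$ and $s=\frac12+z/\log q$. Move the line in \eqref{mellin} to real part $-(1+x)/4$, collecting the residue $\exp\cP_{7/4}(s)$. On the new line $k_{1/4}\ll e^{-x}e^{-|y|^{3/4}}$, and the argument of $\cP_{7/4}$ is $\frac12+(-1+iv+4iy)/\log q$. Estimate this integral, and the one in Lemma \ref{afe}, by Lemma \ref{tight} with $A=4$. We find that there is $B=B(\epsilon)$, independent of $x_0$, such that with probability at least $1-\epsilon+o(1)$
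\begin{equation}\label{half}
\big|\Xi(z)-\exp\big(\Delta_{7/4,0}(\tfrac74z)-R_{7/4}(0)\big)\big|\le Be^{-x+|v|}\qquad\text{for all }z\in\mathcal D .
\end{equation}

By \eqref{ms} and \eqref{inc}, the exponent in \eqref{half} at $z=x_0$ is at most $\sqrt{x_0}$ in size, with probability $1-O(x_0^{-7/8})$. Choose $x_0$ large in terms of $\epsilon$, and apply Lemma \ref{tight} once more with $A=4x_0$. There is then $M=M(\epsilon)$ such that, with probability at least $1-3\epsilon+o(1)$,
$$
|\Xi(x_0)|\ge1/M,\qquad\max_{\mathcal D}|\Xi|\le M,\qquad\max_{|v|\le1}|\Delta_{1,0}(iv)|\le M .
$$
On this event $\log(M/|\Xi|)$ is non-negative and superharmonic in $\mathcal D$, and is at most $2\log M$ at $x_0$. The harmonic measure of $\mathcal D$ seen from $x_0$ has density bounded below on the segment $[-i,i]$. Hence $\int_{-1}^1\log(M/|\Xi(iv)|)dv\ll_\epsilon1$. Since $\xi(v/\log q)=\Xi(iv)\exp(-\Delta_{1,0}(iv))$, it follows that for small $\delta$
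$$
\frac12\int_{-1}^1\Pb\Big(\Big|\xi\Big(\frac v{\log q}\Big)\Big|\le\delta\Big)dv\le3\epsilon+O_\epsilon\Big(\frac1{\log(1/\delta)}\Big)+o(1).
$$
Take $\delta$ small, and choose $v$ where the integrand is at most its average. This proves the proposition with $4\epsilon$ in place of $\epsilon$.

\section{Proof of Proposition \ref{P4}}

\noindent For $p\nmid2q$ write $g'\prec_pg$ if $g'=gh$ with $h\in K_p\diag(1,\dots,1,p^{-1})K_p/K_p$. Then $\Lambda'_{g'}$ runs over the sublattices of index $p$ in $\Lambda'_g$, and $|x|'_g=p^{1/n}|x|'_{g'}$. In particular $m_j(g)\le p^{1/n}m_j(g')$. The operator
$$
T\phi(g)=\sum_p\overline{a_p}\,p^{-(n-1)/2}\sum_{g'\prec_pg}\phi(g')
$$
is normal, has norm $q^{O(1)}$, and acts on $\pi$ by the conjugate of $\sum a_p\lambda(p)$. We must bound $\|T^k\phi_0\|$. In order to use sharp cutoffs we combine $T$ with a smoothing operator.

\begin{lemma}\label{moll}
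There is a self-adjoint contraction $f$, given by right convolution with a signed measure on $G(\R)$ supported on $\|h-1\|_*=o(1)$, such that $\|f\phi_0-\phi_0\|$ and the operator norm $\|1_\cN f\|$ on $\mathcal H$ are negligible.
\end{lemma}

\begin{proof}
Let $f_0$ be convolution with a smooth probability density on $\|h-1\|_*\le q^{-\omega/2}$, obtained by rescaling a fixed bump function. By \eqref{star} we have $\cS_l(f_0\phi)\ll_lq^{l\omega/2}\|\phi\|$, so $\|1_\cN f_0\|$ is negligible by Lemma \ref{decay}. Also $\|(1-f_0f_0^*)^l\phi_0\|\ll_lq^{-l\omega/2}$ by \eqref{smooth}. Take $f=1-(1-f_0f_0^*)^{\lceil\log q\rceil}$, which is $f_0$ times an operator of norm at most $\lceil\log q\rceil$.
\end{proof}

The operator $f$ commutes with $T$ and $T^*$, so $Tf$ is normal. By \eqref{star}, the displacements in $f$ change the norms $|x|'_g$ by factors $1+o(1)$. Put $J=\lceil(4k+4)/\eta\rceil+1$, and for $1\le j\le J$ put
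$$
X_j=q^{2k+(j-1)(2-\eta/2)},\qquad r_j=q^{(2k+4(j-1))/n},
$$
$$
\Omega_j=\{g:m_1^n\le X_j,\ m_j\le r_j\},\qquad\mathcal E_j=\{g:m_{j+1}>r_{j+1}\}.
$$
If $C$ is large, our hypothesis on $n$ ensures that $n>J$, that $1/n\le\eta/4$, and that $r_J^J\le q^{\eta/4}$. Let $\tau_j$ be the operator norm of $Tf1_{\Omega_j}$ on $\mathcal H$.

\begin{lemma}\label{block}
For $1\le j<J$ we have $\|1_{\mathcal E_j}Tf1_{\Omega_j}\|^2\ll k/\eta^2$, with an absolute constant.
\end{lemma}

We first deduce the proposition. The operator $Tf$ takes functions supported on $\Omega_j$ to functions supported where $m_1^n\le X_{j+1}$, and this set lies in $\mathcal E_j\cup\Omega_{j+1}$. By normality,
$$
\|1_{\Omega_{j+1}}Tf\|=\|(Tf)^*1_{\Omega_{j+1}}\|=\tau_{j+1}.
$$
Therefore $\tau_j^2\le O(k/\eta^2)+\tau_{j+1}^2$. If $g\in\Omega_J$ were not in $\cN$, then Lemma \ref{geom}(a) would give $q^{2(J-1)}\le qX_J$, that is $(J-1)\eta/2\le2k+1$, which is false. So $\Omega_J\subset\cN$, and $\tau_J$ is negligible by Lemma \ref{moll}. Hence $\tau_1\ll k\eta^{-3/2}$, with an absolute constant.

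On the support of $\phi_0$ we have $m_1\ll1$, so $(Tf)^i\phi_0$ is supported on $\Omega_1$ for $i<k$. Thus $\|(Tf)^k\phi_0\|\le\tau_1^k\|\phi_0\|$. Since $(Tf)^k\phi_0-T^k\phi_0$ is negligible, Proposition \ref{P4} follows.

\begin{proof}[Proof of Lemma \ref{block}]
Let $\phi\in\mathcal H$ be supported on $\Omega_j$, with $\|\phi\|\le1$. As $Tf$ increases $m_{j+1}$ by a factor at most $q^{2/n}$, we may assume that $m_{j+1}>q^{2/n}r_j$ on the support of $\phi$. We shall lift $T$ to a space on which it behaves like a creation operator.

Let $\mathcal K$ be the Hilbert space of functions $F(g,M)$, where $M$ runs over the subgroups of $\Q^n$ isomorphic to $\Z^j$. The invariance properties and the norm are as in Lemma \ref{decay}, with $M$ in place of $v$. The operators $T$ and $f$ act through the variable $g$, and $T$ is still normal. Let $\mathcal K^+$ be the subspace of functions supported on $M\subset\Lambda'_g$, and $\Pi$ the projection to it. Then $T$ preserves $\mathcal K^+$. Call its restriction $U$, so that $U^*=\Pi T^*$. Both commute with $f$. We claim that
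\begin{equation}\label{heis}
\|UF\|^2\le\|U^*F\|^2+2\|F\|^2\qquad(F\in\mathcal K^+).
\end{equation}
Indeed $\|UF\|^2=\|T^*F\|^2=\|U^*F\|^2+\|(1-\Pi)T^*F\|^2$. If $M\not\subset\Lambda'_{g'}$, then at most one term in the sum defining $T^*F(g',M)$ is non-zero, because that term must have $\Lambda'_g=\Lambda'_{g'}+M$. A lattice has at most $2p^{n-1}$ sublattices of index $p$, so $\|(1-\Pi)T^*F\|^2\le2\sum|a_p|^2\|F\|^2$. This proves \eqref{heis}.

When $m_{j+1}(g)>m_j(g)$, let $M_g$ be the intersection of $\Lambda'_g$ with the span of its vectors of length at most $m_j(g)$. For $\varphi\in\mathcal H$ supported on such $g$, put $\varphi^\sharp(g,M)=\varphi(g)1_{M=M_g}$. This is an isometry into $\mathcal K^+$. If $m_{j+1}\ge q^{2/n}m_j$ on the support of $\varphi$, then the displacements in $f$ do not change $M_g$, and so $f\varphi^\sharp=(f\varphi)^\sharp$. Put $F=f\phi^\sharp$ and $x_i=\|U^{*i}F\|$.

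\smallskip
\emph{A bounded power of $U^*$ almost kills $F$.} Suppose that $g'\prec_pg$ and $M_g\subset\Lambda'_{g'}$. In passing from $g$ to $g'$, the minima $m_1,\dots,m_j$ are multiplied by exactly $p^{-1/n}$, and $m_{j+1}$ by at least this factor; moreover $M_{g'}=M_g$. Take $l=\lceil(2k+2J+1)/\eta\rceil$, which is at most an absolute constant times $k/\eta^2$. Then $U^{*l}\phi^\sharp=\varphi^\sharp$, where $\|\varphi\|\le q^{O(l)}$, and $\varphi$ is supported where $m_{j+1}\ge q^{2/n}m_j$ and $m_1^n\le X_jq^{-l\eta}\le1/q$. By Lemma \ref{geom}(a), $f\varphi$ is supported on $\cN$. So $x_l=\|f\varphi\|$ is negligible.

By Cauchy's inequality and \eqref{heis},
$$
x_{i+1}^2=\langle U^{*i}F,UU^{*(i+1)}F\rangle\le x_i(2x_{i+1}^2+x_{i+2}^2)^{1/2}.
$$
Thus $(x_{i+1}/x_i)^2\le2+(x_{i+2}/x_{i+1})^2$ as long as $x_{i+1}\ne0$. If $x_1^2>(2l+1)x_0^2$, it follows that $x_1\le x_2\le\dots\le x_l$. In either case $x_1^2\le(2l+1)x_0^2+x_l^2$, and one more use of \eqref{heis} gives
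\begin{equation}\label{UF}
\|UF\|^2\le2l+3+o(1).
\end{equation}

\smallskip
\emph{Comparison of $UF$ with $Tf\phi$.} Let $g\in\mathcal E_j$ with $g\notin\cN$. Suppose that $g'\prec_pg$ contributes to $Tf\phi(g)$. Then $M_{g'}$ contains $j$ independent vectors with $|x|'_g\le q^{2/n}r_j<r_{j+1}<m_{j+1}(g)$. So $M_g$ is defined and spans the same space, and $M_{g'}=M_g\cap\Lambda'_{g'}$ has index $1$ or $p$ in $M_g$.

In the norm $|\cdot|'_g$, the covolume of $M_{g'}$ is at most $r_J^J\le q^{\eta/4}$. By Minkowski's theorem and Lemma \ref{geom}(a), that of $M_g$ is $\gg m_1(g)^j\ge q^{-1/n}$. The index is therefore $\ll q^{\eta/2}$, and since $p>q^\eta$ it equals $1$. Hence $Tf\phi(g)=UF(g,M_g)$ whenever $g'$ as above exists, and otherwise $Tf\phi(g)=0$. As $1_\cN fT\phi$ is negligible, we conclude that $\|1_{\mathcal E_j}Tf\phi\|\le\|UF\|+o(1)$. Now apply \eqref{UF}.
\end{proof}

\section{Proof of Proposition \ref{P5}}

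\begin{lemma}\label{shift}
Fix $0<\eta<1$. Let $a_p$ be supported as in Proposition \ref{P4}, with $\sum|a_p|^2$ bounded, and put $P(t)=\re\sum a_p\lambda(p)p^{-it}$. If $|t|\le1/\log q$, then $\E e^{iP(t)}-\E e^{iP(0)}\to0$.
\end{lemma}

\begin{proof}
Fix $k$. Expanding in Schur polynomials,
$$
\E P(t)^k=\sum_{\Nm\mu,\Nm\nu\le q^{2k}}c_{\mu,\nu}\Big(\frac{\Nm\mu}{\Nm\nu}\Big)^{it}\E\,\overline{\chi_\mu}\chi_\nu,\qquad\sum|c_{\mu,\nu}|\le q^{O(k)} .
$$
For large $n$, Lemma \ref{orth}(b) shows that this differs negligibly, uniformly in $t\in\R$, from a trigonometric polynomial with frequencies at most $\log B_n$ in size. Proposition \ref{P4} applies to the coefficients $a_pp^{-it}$ for every real $t$, so this trigonometric polynomial is bounded on the whole real line. Bernstein's inequality now gives $\E P(t)^k-\E P(0)^k\ll_{n,k}1/\log q$, which is $o(1)$.

Along any subsequence on which the laws of $P(t)$ and $P(0)$ converge, the two limits therefore have the same moments. By Proposition \ref{P4} the $2k$-th moment is at most $(ck)^{2k}$, with $c$ independent of $k$. Such laws are determined by their moments, and so the limits agree.
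\end{proof}

By \eqref{mellin},
$$
\xi_\eta(t)=\frac{e^{-R_{2-\eta}(t)}}{2\pi i}\int_{(1)}\exp\Delta_{2-\eta,t}\Big(\Big(\frac2\eta-1\Big)z\Big)k_\eta(z)\,dz .
$$
Together with \eqref{ms} and Lemma \ref{tight}, this shows that $\mathbf X(t)$ is tight. By Cauchy's formula, Lemma \ref{tight} also bounds the derivative of $\Delta_{2-\eta,t}$. So, outside a set of arbitrarily small probability, we may replace the integral by a fixed finite Riemann sum with an arbitrarily small error. It remains to compare, at $t$ and at $0$, the joint laws of finitely many of the variables $\Delta_{\theta,t}(z)$ and $R_\theta(t)$, with fixed $z$ and fixed $\theta<2$.

By the Cram\'er--Wold device it suffices to compare the characteristic functions of a real linear combination of their real and imaginary parts. Such a combination has the form
$$
\re\sum_{m\le q^{\theta'}}c_mb(m)m^{-\frac12-it},
$$
with $\theta'<2$ fixed, and with coefficients $c_m\ll\log m/\log q$ that do not depend on $t$. Let $\eta'$ be small. By \eqref{ms}, the terms with $m\le q^{\eta'}$, with $m=q$, or with $m$ not prime have mean square $O(\eta'^2)+o(1)$. Lemma \ref{shift} applies to the remaining terms. Letting $\eta'\to0$ completes the proof.

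\section{Discussion}

\noindent The starting point of this work is the proof of Selberg's theorem by Radziwi\l\l{} and Soundararajan \cite{RS17}. From it we take the plan of comparing an $L$-function with the exponential of a prime sum, and Proposition \ref{P3} plays the role of their first proposition. They observe that for central values in a family there is no counterpart of that step, since a positive proportion of the values might vanish. Propositions \ref{P4} and \ref{P5} supply such a step in large degree.

The upper bound half of the Keating--Snaith conjecture was proved in various families by Hough \cite{Hough} and by Radziwi\l\l{} and Soundararajan \cite{RS15}; see \cite{McG} for a recent example. Hough obtained the full conjecture from a hypothesis on low-lying zeros. Under GRH, a fixed fraction of the conjectured lower bound was obtained in \cite{RS23,LS}. Bui, Evans, Lester and Pratt \cite{BELP} proved central limit theorems with weights that vanish when the central value does. Algebraic methods give density one non-vanishing in some families, notably for quadratic twists of elliptic curves \cite{Smith,OAI}, but they do not give the typical size of the values; see the discussion in \cite{Sound}. In higher degree, non-vanishing results for standard $L$-functions include \cite{Tsu,WW}. As far as we know, Theorem \ref{main} is the first unconditional two-sided case of the conjecture for cuspidal $L$-functions over a number field.

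The norm $\|\cdot\|_*$ and the archimedean weight are modelled on the approximate congruence subgroups of Jana and Nelson \cite{JN}. Orthogonality relations like Lemma \ref{orth}(a) were proved with the Kuznetsov formula by Blomer \cite{Blomer} in the level aspect and by Jana \cite{Jana} in the archimedean conductor aspect; Jana also uses a supercuspidal place to remove the continuous spectrum. Lemma \ref{decay} is a uniform version of the classical rapid decay of cusp forms, and the deduction of \eqref{UF} from \eqref{heis} imitates the familiar bound for a creation operator on states with boundedly many particles. The new points are the use of these facts, together with normality, to reach polynomials whose length is an arbitrarily large power of the conductor, and the transfer to the central point.

The degree has to grow for the following reason. A Hecke polynomial of length $X$ changes the normalized lengths of lattice vectors by only $X^{1/n}$. When $n$ is large compared with $\log X/\log q$, the short vectors of $\Lambda'_g$ therefore generate a sublattice of bounded rank, which a Hecke operator at a large prime cannot enlarge without raising its rank. For fixed $n$ we control only about $\sqrt n$ moments, and so obtain only an approximate limit law. Letting a second parameter grow is reminiscent of the large finite field limit of Katz and Sarnak \cite{KS}, although here the ground field stays $\Q$. The large archimedean conductor enters in Lemma \ref{geom}(b), where it forces all short marked vectors to have comparable lengths.

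The proof also excludes zeros very near the central point. By \eqref{half}, the functional equation and \eqref{gamma}, the maximum of $|\Xi|$ on the unit disc is bounded in probability. Since $1/\Xi(0)$ is bounded in probability too, the Schwarz lemma shows that for any $\delta=o(1)$ almost all $L(s,\pi)$ have no zero with $|s-\frac12|\le\delta/\log q$.

We have not removed the harmonic weights, nor estimated $q_0(n)$. The argument rests on invariance under vertical shifts, and so it does not apply as it stands to orthogonal or symplectic families. The conjecture for the classical families of fixed degree remains open.

\begin{thebibliography}{99}

\bibitem{Blomer} V.~Blomer. Density theorems for $GL(n)$. \emph{Invent. Math.}, 232, 2023.

\bibitem{BELP} H.~M. Bui, N.~Evans, S.~Lester, and K.~Pratt. Weighted central limit theorems for central values of $L$-functions. arXiv:2109.06829.

\bibitem{FGKV} E.~Frenkel, D.~Gaitsgory, D.~Kazhdan, and K.~Vilonen. Geometric realization of Whittaker functions and the Langlands conjecture. \emph{J. Amer. Math. Soc.}, 11:451--484, 1998.

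\bibitem{Hough} B.~Hough. The distribution of the logarithm in an orthogonal and a symplectic family of $L$-functions. arXiv:1109.1783.

\bibitem{HU} R.~Howe and T.~Umeda. The Capelli identity, the double commutant theorem, and multiplicity-free actions. \emph{Math. Ann.}, 290:565--619, 1991.

\bibitem{Jana} S.~Jana. Applications of analytic newvectors for $GL(n)$. arXiv:2001.09640.

\bibitem{JN} S.~Jana and P.~D. Nelson. Analytic newvectors for $GL_n(\R)$. arXiv:1911.01880.

\bibitem{KS} N.~M. Katz and P.~Sarnak. \emph{Random matrices, Frobenius eigenvalues, and monodromy}. Amer. Math. Soc., 1999.

\bibitem{KeSn} J.~P. Keating and N.~C. Snaith. Random matrix theory and $L$-functions at $s=1/2$. \emph{Comm. Math. Phys.}, 214:91--110, 2000.

\bibitem{LS} D.~Lesesvre and A.~I. Suriajaya. A connection between low-lying zeros and central values of $L$-functions. arXiv:2605.12688.

\bibitem{LRS} W.~Luo, Z.~Rudnick, and P.~Sarnak. On the generalized Ramanujan conjecture for $GL(n)$. \emph{Proc. Sympos. Pure Math.}, 66, Part 2:301--310, 1999.

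\bibitem{McG} L.~McGoldrick. Distribution of central values of Hecke $L$-functions of $n$-th order characters. arXiv:2610.17144.

\bibitem{MS} W.~M\"uller and B.~Speh. Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$. \emph{Geom. Funct. Anal.}, 14:58--93, 2004.

\bibitem{OAI} OpenAI. Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves. Preprint, github.com/openai/math, 2026.

\bibitem{RS15} M.~Radziwi\l\l{} and K.~Soundararajan. Moments and distribution of central $L$-values of quadratic twists of elliptic curves. \emph{Invent. Math.}, 202:1029--1068, 2015.

\bibitem{RS17} M.~Radziwi\l\l{} and K.~Soundararajan. Selberg's central limit theorem for $\log|\zeta(\frac12+it)|$. \emph{Enseign. Math.}, 63:1--19, 2017.

\bibitem{RS23} M.~Radziwi\l\l{} and K.~Soundararajan. Conditional lower bounds on the distribution of central values in families of $L$-functions. arXiv:2308.00169.

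\bibitem{Smith} A.~Smith. The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture. Preprint, 2025.

\bibitem{Sound} K.~Soundararajan. The distribution of values of zeta and $L$-functions. arXiv:2112.03389.

\bibitem{Tsu} M.~Tsuzuki. Hecke--Maass cusp forms on $PGL_n$ of large levels with non-vanishing $L$-values. arXiv:2103.07835.

\bibitem{WW} H.~Wang and S.~Wang. Non-vanishing of central $GL_3$ $L$-values in the level aspect. arXiv:2611.17891.

\end{thebibliography}

\end{document}
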